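\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\def\GL{{\rm GL}}\def\Mat{{\rm Mat}}\def\Lie{{\rm Lie}}
\def\V{\mathcal V}\def\W{\mathcal W}\def\M{\mathcal M}\def\Sc{\mathcal S}\def\B{\mathcal B}
\def\K{\mathsf K}\def\F{\mathbb F}\def\la{\lambda}\def\ve{\varepsilon}
\def\ini{{\rm in}}\def\wt{{\rm wt}}

\begin{document}
\title[Measure rigidity for unipotent groups]{Measure rigidity for unipotent groups on homogeneous spaces in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an algebraic group over a local field of positive characteristic, and let $\Gamma$ be an arithmetic subgroup or a uniform lattice. We show that every probability measure on $G/\Gamma$ which is ergodic under a split unipotent subgroup is homogeneous. We assume no invariance under a torus and no bound on the characteristic.
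\end{abstract}
\maketitle

\section{Introduction}

In characteristic zero, an ergodic probability measure for a unipotent flow on a homogeneous space is homogeneous. This is Ratner's theorem \cite{Ra1,Ra2}; see also Margulis and Tomanov \cite{MT}. Over local fields of positive characteristic the corresponding statement has remained open.

The obstacle is inseparability. The known proofs enlarge the stabilizer of the measure by following the divergence of nearby orbits, and they end because its dimension increases. In characteristic $p$ the new elements may fill only a line over a subfield $k^{p^n}$, and $n$ may grow at each step.

Earlier work treats horospherical groups \cite{Mo}, certain joinings \cite{EM}, and semisimple groups in large characteristic \cite{EG}. The closest result, used in \cite{ELM}, is due to Mohammadi and Salehi Golsefidy \cite{MS}. They classify measures that are ergodic under a horospherical subgroup $U$ of an almost simple group and are also invariant under a split torus $S$ of that group which expands $U$. The torus is what makes their process end. We remove the torus and allow any split unipotent group.

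Let $k=\F((\theta^{-1}))$, with $\F$ finite of characteristic $p$. Let $G\subset\GL_d(k)$ be the group of points of a linear algebraic $k$-group, and let $\Gamma\subset G$ be discrete. A \emph{curve} is a polynomial map $\eta:k\to\GL_d(k)$ with $\eta(0)=1$ whose values generate a unipotent group. A split unipotent subgroup, over $k$ or over some $k^{p^n}$, is generated by curves of bounded degree. A probability measure on $G/\Gamma$ is \emph{homogeneous} if it is carried by a closed orbit of its stabilizer. Consider the following conditions.
\begin{itemize}
\item[(A)] $\Gamma\subset\GL_d(\F[\theta])$.
\item[(B)] $\sup_{g\in G}|K\cap g\Gamma g^{-1}|<\infty$ for a compact open subgroup $K\subset G$.
\end{itemize}
Condition (B) holds for uniform lattices, and whenever the finite $p$-subgroups of $\Gamma$ have bounded order.

\begin{thm}[Unipotent case]\label{main}
Suppose $\Gamma$ satisfies {\rm(A)} or {\rm(B)}, and let $U\subset G$ be generated by curves of bounded degree. Then every $U$-invariant ergodic probability measure on $G/\Gamma$ is homogeneous.
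\end{thm}

\begin{cor}[Arithmetic case]
Let $\mathbb G$ be a linear algebraic group over a global function field $l$, let $\mathcal T$ be a finite nonempty set of places, and put $G=\prod_{v\in\mathcal T}\mathbb G(l_v)$. Let $\Gamma$ be commensurable with a subgroup of $\mathbb G(\mathcal O_{\mathcal T})$. If $U$ is generated by finitely many split unipotent $l_v$-subgroups, then every $U$-invariant ergodic probability measure on $G/\Gamma$ is homogeneous.
\end{cor}

\begin{proof}
After lifting the measure to a finite cover and taking an ergodic component, we may assume $\Gamma\subset\mathbb G(\mathcal O_{\mathcal T})$. Choose $\theta\in l$ whose set of poles is $\mathcal T$. Then $\mathcal O_{\mathcal T}$ is free of finite rank over $\F_p[\theta]$, and restriction of scalars gives (A).
\end{proof}

The first part of the proof needs no condition on $\Gamma$. It gives the following extension of \cite[Thm.~1.2]{MS} in characteristic $p$.

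\begin{thm}[Perfect case]\label{perfect}
If $[U,U]$ is dense in $U$, then Theorem~\ref{main} holds for every discrete $\Gamma$.
\end{thm}

The proof follows the outline of \cite{MT}: drift, a hyperbolic element, and entropy. The new point is to work with the group of \emph{curves} that preserve the measure, rather than the group of their values. (Groups of polynomial maps of this kind are familiar from \cite{Le}.) The substitution $t\mapsto at$ acts on curves with positive weights. By a result of \cite{MS}, the curves of each degree therefore form an algebraic group, although no torus is known to preserve the measure.

In \S\ref{s:drift} we run the drift argument inside $\GL_d(k[t])$. This controls two nearby orbits up to time $T^{1-\delta}$ for every $\delta>0$, where $T$ is the time at which the drift would acquire a diagonal part. In \S\ref{s:torus} we show that this suffices to find a torus whose expanded subgroup in the stabilizer is algebraic. The grading used there solves an extremal problem, in the spirit of Kempf \cite{Ke}. A counting argument in \S\ref{s:proof} then produces a hyperbolic element, to which the entropy argument of \S\ref{s:hyp} applies.

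We do not prove Theorem~\ref{main} for an arbitrary discrete subgroup, nor for products of fields of different characteristics. In those settings \cite[Thm.~1.1]{MS} is not superseded. Conditions (A) and (B) are used only in Lemma~\ref{tight}. We do not treat orbit closures.

\section{Notation and preliminary lemmas}

\subsection{Algebraic groups and gradings}
Normalize $|\theta|=e$. Write $\GL=\GL_d(k)$, and regard measures on $G/\Gamma$ as measures on $\GL/\Gamma$. An \emph{algebraic group} is a Zariski closed subgroup of $\GL$, identified with the smooth $k$-group in which it is dense. A \emph{rational curve} in a closed group $L$ is a rational map $\phi$ from $k$ to $L$ with $\phi(0)=1$. Characters are trivial on curves. We write $\alpha(s,L)$ for the modulus of conjugation by $s$ on $L$.

The letter $q$ always denotes a power of $p$. Restriction of scalars embeds $\GL$ in $\GL_{dq}(k^q)$, so we may speak of $k^q$-algebraic sets and maps. \emph{Passing to $k^q$} means replacing $(k,d,\theta)$ by $(k^q,dq,\theta^q)$. This preserves (A), (B), and the groups generated by curves (of bounded degree). Indeed, a curve $\eta$ over $k$ is covered by the curves $\eta(ct)$ over $k^q$, and a curve $\eta$ over $k^q$ has the same image as the curve $\eta(t^q)$ over $k$.

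A \emph{grading} $\la$ attaches real weights to a basis of $k^d$. We write $\la_{il}$ for the resulting weight of the matrix unit $E_{il}$. Integral gradings are cocharacters. Let $W^\pm=W^\pm(\la)$ be the unipotent groups of positive and negative weight, $Z=Z(\la)$ the Levi subgroup, and $P^\pm=ZW^\pm$. Let $\pi_+$ be the projection to positive weights, and put
\[
\Delta(h)=\det\bigl(X\mapsto\pi_+(hX)\ \text{on }\Lie\,W^+\bigr).
\]
This is a product of positive powers of the leading block minors of $h$. It is nonzero exactly on $P^-W^+$, and $\Delta(p^-hp^+)=\Delta(p^-)\Delta(h)\Delta(p^+)$ for $p^\pm\in P^\pm$.

If a cocharacter $\la$ normalizes a connected algebraic group $H$, put $W_H^\pm=H\cap W^\pm$ and $Z_H=H\cap Z$. The closed group $N_H(\la)$ generated by $W_H^\pm$ is normal in $H$, and $H=N_H(\la)Z_H$; see \cite[Lemma 2.1]{MS} and its proof.

Every $s\in\GL$ has a power of the form $\la(\theta)c$, where $c$ commutes with the cocharacter $\la$ and generates a relatively compact group. We call $\la$ the \emph{hyperbolic part} of $s$, and call $s$ \emph{hyperbolic} if $\la$ is nontrivial. Every $k^q$-algebraic group containing $s$ contains $\la(k^{q\times})$. A group generated by curves that has no hyperbolic element is unipotent, because the characteristic polynomial of a product of curves is then bounded, hence constant.

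\subsection{Groups of curves}

\begin{thm}[{\cite[Prop.~4.1]{MS}, \cite[9.12, 9.13]{BS}}]\label{alg}
Let $\mathbb G_m$ act with positive weights on a connected unipotent $k$-group $\W$, and let $\V\subset\W$ be a $k^\times$-invariant subgroup. Then $\V$ is a connected $k^q$-algebraic group, where $q$ depends only on the weights. It has a $k^{q\times}$-invariant cross section $\Sc\ni1$, equivariantly isomorphic to an affine space with positive weights, such that $\Sc\times\V\to\W$ is an isomorphism over $k^q$.
\end{thm}

Given a grading $\la$ and $\delta>0$, give the monomial $E_{il}t^m$ the weight $\la_{il}-\delta m$. The monomials of positive weight with $m\ge1$ span a finite dimensional nilpotent algebra $\M^+$. Thus
\[
\W(\la,\delta)=1+\M^+
\]
is a unipotent group of curves, normalized by $P^+$. The curves in $W^+$ of a given degree all belong to it once $\delta$ is small. The dilations $D_a\eta(t)=\eta(at)$ act on it with positive weights. Hence Theorem~\ref{alg} applies to the curves in $\W(\la,\delta)$ with values in any given subgroup.

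\begin{lem}\label{germ}
Let $L$ be a closed group normalized by an element $s$ with hyperbolic part $\la$. Let $L^\pm$ be generated by the curves in $L\cap W^\pm$.
\begin{enumerate}
\item For large $q$, the groups $L^\pm$ are connected, $k^q$-algebraic, and normalized by $\la(k^{q\times})$.
\item Suppose $L^+$ is $k^q$-algebraic, and let $H$ be the $k^q$-Zariski closure of a group generated by rational curves in $L$. Then $H$ lies in the $k^q$-Zariski closure of $P^-L^+$. In particular $H\cap W^+\subset L^+$. The same holds with the signs reversed.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The curves in $\W(\la,\delta)$ with values in $L$ form a $k^q$-algebraic group. It is normalized by $s$, hence by $\la(k^{q\times})$. By Theorem~\ref{alg}, the group $L_\delta$ of their values is connected and algebraic over some $k^{q'}$. The integer $\alpha(s,L_\delta)\le\alpha(s,W^+)$ increases whenever $L_\delta$ does, so $L_\delta=L^+$ for small $\delta$.

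(2) Products of rational curves and their inverses restrict to rational curves on lines through the origin. So it suffices to show that a rational curve $\phi$ in $L$ lies in $P^-L^+$ near $0$. Pass to a suitable $k^q$ and assume $s=\la(\theta)c$. Write $\phi=pbv$, with $p\in P^-$, $v\in L^+$, and $b$ in a cross section $\Sc$ for $L^+$.

Suppose $b\not\equiv1$. Choose $\ve_n$ so that the largest Taylor coefficient of $\la(\theta)^nb(\ve_nt)\la(\theta)^{-n}$, in the coordinates of $\Sc$, has size comparable to $1$. Then $\ve_n$ decays exponentially, so only finitely many coefficients survive in the limit. Along a subsequence with $c^n\to1$ we obtain a nontrivial curve in $\Sc$. It is the limit of $s^n\phi(\ve_nt)v(\ve_nt)^{-1}s^{-n}$, so it lies in $L$, and hence in $L^+$. This is a contradiction.
\end{proof}

\begin{lem}\label{lift}
Let $\la$ be a cocharacter of a connected algebraic group $H$. Every curve $\eta$ in $H$ is congruent modulo $N_H(\la)$ to a curve in $Z_H$ of degree at most $d\deg\eta$.
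\end{lem}

\begin{proof}
The Zariski closure of the group generated by $\eta$ is split unipotent. Such a group lies in the split unipotent radical $R$ of a pseudo-parabolic subgroup \cite[Thm.~C.3.8]{CGP}, and $R$ is normalized by a maximal split torus. These tori are conjugate \cite[Thm.~C.2.3]{CGP}, and $H=N_H(\la)Z_H$. So $\la$ normalizes $R'=hRh^{-1}$ for some $h\in N_H(\la)$. We have $R'=W^-_{R'}Z_{R'}W^+_{R'}$, and the middle component of $h\eta h^{-1}$ is the required curve. Its entries are minors of $h\eta h^{-1}$.
\end{proof}

Following \cite{MT}, call a rational curve $\phi$ \emph{$H$-quasiregular} if $f\circ\phi$ is a polynomial for every right $H$-invariant regular function $f$ on $\GL$. Let $\det_F$ denote the determinant of the adjoint action on $\Lie\,F$. Suppose $H$ is the Zariski closure of a group generated by curves, and an $H$-quasiregular $\phi$ normalizes an algebraic group $F\supset H$. Then $\det_F\circ\phi$ is a polynomial, since $H$ fixes the top exterior power of $\Lie\,F$.

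\begin{lem}\label{obs}
Let $H$ be the Zariski closure of a group generated by curves, and let $\phi$ be an $H$-quasiregular rational curve normalizing $H$. Let $Q$ be the algebraic group generated by $\phi$, and let $\chi$ be a character of $Q$ that is trivial on the geometric points of $Q\cap H$. If $\det_H\circ\phi$ is constant, so is $\chi\circ\phi$.
\end{lem}

\begin{proof}
Work over $\bar k$. For large $r$, the normalizer $N(H)$ is the stabilizer of the space of distributions of order at most $r$ on $H$, inside the corresponding space for $\GL$. Let $y$ be the top exterior power of this subspace. As $H$ is smooth, $N(H)$ multiplies $y$ by a power of $\det_H$. So $H$ and $\phi$ fix $y$.

Choose a homogeneous polynomial $f_0$ with $f_0(y)=1$ such that $\{f_0\ne0\}$ meets the orbit of $[y]$ in an affine set. The morphism $\GL/H\to\GL/N(H)$ is affine, so $\{x:f_0(xy)\neq0\}/H$ is affine. Suitable powers $\chi^{\pm m}$ are regular on its closed subvariety $QH/H$. Extend them and multiply by a power of $f_0(xy)$. This gives right $H$-invariant regular functions on $\GL$ that agree with $\chi^{\pm m}$ along $\phi$. Thus $\chi^m\circ\phi$ and its inverse are both polynomials.
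\end{proof}

\subsection{Ergodic measures}

\begin{lem}\label{bd}
Let a group generated by curves act ergodically on a probability space. Every measurable equivariant map to the projective space of a $k^q$-rational representation is essentially constant. The same holds for equivariant families of $k^q$-subvarieties of such a representation.
\end{lem}

\begin{proof}
A curve $\eta$ preserves a flag, so it acts polynomially on the affine cells of the projective space. A point that is not fixed leaves every compact subset of its cell as $t\to\infty$. An invariant probability measure is therefore carried by the fixed points, and the map is invariant under $\eta$. For subvarieties, apply this to the part of the ideal of each degree.
\end{proof}

The next lemma is \cite[Prop.~3.2]{MT} in our setting.

\begin{lem}\label{hull}
Let $\mu$ on $\GL/\Gamma$ be ergodic under a group generated by curves. There is a connected algebraic group $E$, the \emph{hull} of $\mu$, and a point $x$ such that $\mu(Ex)=1$ and $\mu(Dx)=0$ for every proper subvariety $D\subset E$. The hull contains all rational curves that preserve $\mu$, and it can only shrink on passing to $k^q$.
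\end{lem}

\begin{proof}
Let $D\subset\GL$ be a minimal subvariety of positive measure for the lift of $\mu$. As $h$ ranges over the stabilizer of $\mu$, the sets $hD\Gamma/\Gamma$ have equal measure, and any two are equal or essentially disjoint. So there are only countably many sets $hD$, and every rational curve in the stabilizer preserves $D$. By ergodicity $D\Gamma/\Gamma$ is conull, so $D$ is unique up to right translation by $\Gamma$.

Let $F$ be the Zariski closure of $\Gamma_D=\{\gamma\in\Gamma:D\gamma=D\}$. By minimality we may view $\mu$ on $D/\Gamma_D$. Its image in $\GL/F$ is a point mass by Lemma~\ref{bd}. Hence $D=g_0F$, and we take $E=g_0Fg_0^{-1}$.
\end{proof}

\begin{lem}[{\cite[Lemma 10.1]{MT}}]\label{normal}
Let $B$ be a closed normal unimodular subgroup of a locally compact second countable group $Q$, and let $\Lambda\subset Q$ be discrete. Every $B$-ergodic probability measure on $Q/\Lambda$ is a translate of the invariant measure on $\overline{B\Lambda}/\Lambda$.
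\end{lem}

Groups generated by curves are unimodular, since unipotent elements have finite order. An orbit of a closed group which carries a finite invariant measure is closed \cite[Thm.~1.13]{Rag}.

\begin{lem}\label{comp}
Let an algebraic group $M$ act continuously on a locally compact second countable space carrying a probability measure $\mu$. Suppose the curves in $M$ that preserve $\mu$ generate a unipotent group whose closure $V$ acts ergodically. Let $V^+\subset V$ be generated by curves of bounded degree, and let $\mu_x$ be the $V^+$-ergodic components. Then for almost every $x$, every curve in $M$ that preserves $\mu_x$ lies in $V$.
\end{lem}

\begin{proof}
We begin with a form of the Mautner phenomenon. Choose a grading with $V\subset W^+$, and $\delta$ so that $\W(\la,\delta)$ contains curves generating $V^+$. Let $f\in L^2(\mu)$ be $V^+$-invariant. Let $\V_f\subset\W(\la,\delta)$ consist of the curves in $V$ that fix $f$, and let $\Sc$ be a cross section for it.

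Suppose $g_j\to1$ in $V$ and no $g_j$ normalizes $\V_f$. After dilating, we find $\xi_j\in\V_f$ with $g_j^{-1}\xi_jg_j\in b_j\V_f$ and $b_j\to b\in\Sc\setminus\{1\}$. But $b_j(t)f=g_j^{-1}\xi_j(t)g_jf\to f$, so $b\in\V_f$, which is absurd. Thus the normalizer of $\V_f$ is open in $V$. Being $k^q$-algebraic, it contains every curve in $V$. So $f$ is fixed by all $V$-conjugates of $V^+$, and therefore $\mu_{vx}=v\mu_x$.

Let $H_q$ be the $k^q$-Zariski closure of the group generated by the curves in $M$ that preserve $\mu_x$. By Lemma~\ref{bd} it is independent of $x$, and $V$ normalizes it. If $H_1$ is unipotent, choose a grading with $VH_1\subset W^+$. Apply Lemma~\ref{bd} to the group of curves in $\W(\la,\delta)$ that lie in $M$ and preserve $\mu_x$. It is independent of $x$, so these curves preserve $\mu$, as required.

Otherwise, for almost every $x$ some product of values of these curves is hyperbolic. Let $\la_x$ be its hyperbolic part. By Lemma~\ref{germ}, $N_{H_q}(\la_x)$ preserves $\mu_x$ for large $q$. There are countably many such groups, since maximal split tori are conjugate. Each is normalized by $V$, because $\la_x$ has the same groups $W^\pm$ in $H_q$ and in the algebraic group generated by $H_q$ and $V$. By ergodicity one of them, $N'=N_{H_q}(\la')$ with $\la'\ne1$, preserves $\mu$.

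Then $N'\subset V$ is unipotent, so it acts trivially on the irreducible constituents of the standard $H_q$-module. Hence $\la'$ acts on each constituent by a scalar. As $H_q$ has no characters, $\la'$ is trivial. This is a contradiction.
\end{proof}

\section{Polynomial drift and the basic lemma}\label{s:drift}

\subsection{The drift map}
Let a closed group $M\subset\GL$ act continuously on a totally disconnected, locally compact, second countable space $Y$ carrying a probability measure $\mu$. We treat two settings together.
\begin{itemize}
\item[(L)] $\M=\Mat_d(k[t])$ and $\W=\W(\la,\delta)$. The group $\V$ consists of all curves in $\W$ that lie in $M$ and preserve $\mu$. It acts on $Y$ through evaluation at $t=1$. We assume this action is ergodic, and put $\mu_x=\mu$.
\item[(C)] $\la$ is a cocharacter, $\M=\Mat_d(k)$, $\W=W^+=1+\M^+$, and $D_a$ is conjugation by $\la(a)$. The group $\V\subset M\cap W^+$ is connected, algebraic, normalized by $\la$, and preserves $\mu$, with ergodic components $\mu_x$. We assume that, for almost every $x$, every curve in $M\cap W^+$ that preserves $\mu_x$ lies in $\V$.
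\end{itemize}
Fix a cross section $\Sc$ for $\V$. In (C) we take it over $k$, by \cite[9.13]{BS}.

For $X\in\M$ let $\|X\|_n$ be the maximum of $|x|e^{-nw}$, taken over the coefficients $x$ of $X$, where $w$ is the weight of the corresponding monomial. This norm is submultiplicative, and
\begin{equation}\label{norms}
\|X\|_{n-r}\le\max\bigl(\|X\|_0,\ e^{-cr}\|X\|_n\bigr)\qquad(0\le r\le n).
\end{equation}
The compact groups $\V_n=\{\sigma\in\V:\|\sigma\|_n\le1\}$ exhaust $\V$, and the indices $[\V_{n+1}:\V_n]$ are bounded. Let $f$ be a $k^q$-polynomial of bounded degree on $\W$. Interpolation along $a\mapsto(D_a\tau)\sigma$ gives
\begin{equation}\label{interp}
\sup_{\V_{n+1}}|f|\le C\sup_{\V_n}|f|,\qquad |f(\tau\sigma)-f(\sigma)|\le Ce^{-cr}\sup_{\V_n}|f|
\end{equation}
for $\tau\in\V_{n-r}$ and $\sigma\in\V_n$.

Let $g\in M$, $\sigma\in\V$ and $h=g^{-1}\sigma g$. Let $\pi_+$ be the projection to $\M^+$. The equation $\pi_+(h(1+X))=0$ is linear in $X\in\M^+$. Denote its determinant by $\Delta(\sigma)$; in (C) it is $\Delta(h)$. When $\Delta(\sigma)\neq0$, put $p=h(1+X)$ and write $(1+X)^{-1}=b\sigma'$. This gives a factorization
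\begin{equation}\label{fact}
g^{-1}\sigma g=p\,b\,\sigma',\qquad b\in\Sc,\quad\sigma'\in\V,
\end{equation}
in which $p-1$ involves only monomials of weight $\le0$. We call $\psi(\sigma)=pb$ the \emph{drift}. Its values lie in $M$.

By Cramer's rule, for a suitable $m$ the maps $\Delta^mp$ and $\Delta^m(b-1)$ are $k^q$-polynomials in $\sigma$, of degree bounded independently of $g$. Suppose $\sigma\in\V_n$ and $\|g-1\|_n<1$. Then $h=h'\sigma$ with $\|h'-1\|_n\le\|g-1\|_n$. Solving the equation for $h'$ in place of $h$, we get
\begin{equation}\label{small}
|\Delta(\sigma)-1|\le\|g-1\|_n,\qquad\|p-1\|_0\le\|p-1\|_n\le\|g-1\|_n .
\end{equation}

Let $A_nf$ be the average of $f$ over $\V_n$. Call a compact set $\Omega\subset Y$ \emph{regular} if $x\mapsto\mu_x$ is continuous on $\Omega$, the assumption in (C) holds at its points, and
\[
\max_{\sigma\in\V_{n+r}}|A_nf(\sigma x)-\mu_x(f)|\longrightarrow0\qquad(n\to\infty)
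\]
uniformly on $\Omega$, for every $r$ and every locally constant $f$ of compact support.

This convergence holds almost everywhere. To see it, let $f_m(x)=\sup_{n\ge m}|A_nf(x)-\mu_x(f)|$, which tends to $0$ by the martingale theorem. For $n\geq m$ the maximum is at most $[\V_{n+r}:\V_n]\,A_{n+r}f_m(x)$. Now let $n\to\infty$ and then $m\to\infty$. By the theorems of Egorov and Lusin, there are sets of measure arbitrarily close to $1$ that are regular for any countable collection of settings.

\subsection{The basic lemma}
In the rest of this section $\Omega$ is regular, $g_j\to1$ in $M$, both $x_j$ and $g_jx_j$ lie in $\Omega$, and $x_j\to x$. A subscript $j$ refers to \eqref{fact} for $g=g_j$. The following is a version of \cite[\S7.5]{MT}.

\begin{lem}[Basic Lemma]\label{basic}
Let $m_j\to\infty$. Suppose $\|g_j-1\|_{m_j}$ is bounded, and tends to $0$ in case {\rm(L)}. Suppose $\|\Delta_j^m(b_j-1)\|_0$ is bounded on $\V_{m_j}$. If $\sigma_j\in\V_{m_j}$, $\Delta_j(\sigma_j)$ is bounded away from $0$, and $\psi_j(\sigma_j)\to\psi$, then $\psi$ preserves $\mu_x$.
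\end{lem}

\begin{proof}
By Cramer's rule, $\psi_j(\sigma_j)$ and $\sigma_j'$ are bounded in $\|\cdot\|_{m_j}$. We have $\psi\in\W$ in case (L) and $\psi\in P^+$ in case (C). For $\tau\in\V_{m_j-r}$ with $r$ large, \eqref{interp} shows that $\psi_j(\tau\sigma_j)$ is defined, is bounded in $\|\cdot\|_{m_j}$, and is within $Ce^{-cr}$ of $\psi_j(\sigma_j)$ in $\|\cdot\|_0$. By \eqref{fact},
\begin{equation}\label{coc}
\tau g_j\psi_j(\sigma_j)\in g_j\psi_j(\tau\sigma_j)\V .
\end{equation}
Letting $j\to\infty$ with $\tau$ fixed gives $\psi^{-1}\V\psi\subset\V$. Since $\V$ is algebraic, $\psi$ normalizes it.

Let $f$ be locally constant of compact support, invariant under a compact open subgroup $O\subset M$. Put $h_j=g_j\psi_j(\sigma_j)\psi^{-1}$, so that $h_j\to1$. By \eqref{coc},
\[
\tau h_j=o\,\tau',\qquad o=g_j\psi_j(\tau\sigma_j)\psi^{-1},\quad\tau'\in\V .
\]
Fix $r$ large. For large $j$ the element $o$ acts through $O$, and by \eqref{norms} both $o-1$ and $h_j-1$ have $\|\cdot\|_{m_j-r}<1$. Hence $\tau'\in\V_{m_j-r}$.

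Let $\B\subset M$ be the image of $\V_{m_j-r}$. We have shown $\B h_j\subset O\B$. So right multiplication by $h_j$ permutes the finite set $O\backslash O\B$, and $f$ has the same $\B$-average at $y$ and at $h_jy$ for every $y$. Take $y=\psi\sigma_j'x_j$, for which $h_jy=\sigma_jg_jx_j$.

By regularity, the average at $h_jy$ tends to $\mu_x(f)$. The group $\psi^{-1}\V_{m_j-r}\psi$ lies between $\V_{m_j-C}$ and $\V_{m_j+C}$ for some $C$, and $\sigma_j'\in\V_{m_j+C}$. So the average at $y$ tends to $\mu_x(f\circ\psi)$.
\end{proof}

\begin{prop}\label{drift}
Let $n_j\to\infty$.
\begin{enumerate}
\item If $\|g_j-1\|_{n_j}\to0$, then $\|\psi_j-1\|_0\to0$ uniformly on $\V_{n_j}$.
\item In case {\rm(C)}, put $s=\la(\theta)$ and suppose $s^{-n_j}g_js^{n_j}\to\hat g$. Then $\hat g\in W^-$, and $\V\hat g$ lies in the Zariski closure of $P^-\V$.
\item In the situation of {\rm(2)}, let $\eta$ be a curve in $\V$ and put $\Pi(t)=\Delta(\eta(t)\hat g)$. There is a rational curve $\phi$ in $M\cap P^+$ which preserves $\mu_x$, is regular where $\Pi\ne0$, and satisfies $\Delta\circ\phi=\Pi$. It is $\V$-quasiregular, and so is $\phi(ct)$ over $k^q$ for all $c$ and $q$. It lies in the closure of the group generated by the $M$-conjugates of $\V$.
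\end{enumerate}
\end{prop}

\begin{proof}
(1) By \eqref{small} it suffices to treat $b_j$. Let $\beta_j(n)$ be the supremum of $\|b_j-1\|_0$ on $\V_n$. It tends to $0$ for fixed $n$. Suppose $\beta_j(n_j)\ge\ve$ along a subsequence. By \eqref{interp} and \eqref{small} there are $m_j\le n_j$, with $m_j\to\infty$, such that $\beta_j(m_j)\ge\ve$ and $\beta_j(m_j+r)$ is bounded for each fixed $r$. Choose $\sigma_j\in\V_{m_j}$ with $b_j(\sigma_j)\to b\in\Sc\setminus\{1\}$. By Lemma~\ref{basic}, for every $a\in k$, every limit of $b_j(D_a\sigma_j)$ preserves $\mu_x$.

In case (L) such a limit lies in $(D_ab)\V$. So $b(a)$ lies in $M$ and preserves $\mu$ for every $a$, which means $b\in\V$. In case (C) the maps $a\mapsto b_j(D_a\sigma_j)$ subconverge to a curve through $b$ that preserves $\mu_x$, so again $b\in\V$. Both conclusions are absurd.

(2) Clearly $\hat g\in W^-$. By (1), \eqref{norms} and a diagonal argument, $\beta_j(n_j-r)$ is bounded for some fixed $r$. By \eqref{interp}, $\Delta_j^m(b_j-1)$ is then bounded on $\V_{n_j+r}$ for every fixed $r$. Apply \eqref{fact} to $\sigma=s^{n_j}vs^{-n_j}$ and conjugate by $s^{-n_j}$. Since $s^{-n_j}b_js^{n_j}\to1$, we get $\hat g^{-1}v\hat g\in P^-\V$ whenever $\Delta(v\hat g)\neq0$.

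(3) Put $\eta_j=s^{n_j}\eta s^{-n_j}$, and let $\phi$ be a subsequential limit of $\psi_j(\eta_j(t))$. The limit exists because the numerators are bounded polynomials of bounded degree, and the denominators tend to a power of $\Pi$. Lemma~\ref{basic} shows that $\phi$ preserves $\mu_x$. If $f$ is right $\V$-invariant, then $f(\psi_j(\eta_j(t)))=f(g_j^{-1}\eta_j(t)g_j)$ is a polynomial of bounded degree, and so is its limit. The remaining claims are immediate from \eqref{fact}.
\end{proof}

\section{Measures invariant under a hyperbolic element}\label{s:hyp}

In this section $\Gamma$ is any discrete subgroup, and $\Sigma$ is the stabilizer of $\mu$.

\subsection{The entropy argument}
We use two results of \cite{MT}, in the forms recorded in \cite[Thm.~6.8 and Lemma 2.6]{MS}.

\begin{thm}[{\cite[Thm.~9.7]{MT}}]\label{entropy}
Let $a=\la(\theta)$ act ergodically on $(\GL/\Gamma,\sigma)$, and let $B\subset W^-$ be an algebraic group normalized by $a$. If $\sigma$ is $B$-invariant, then $\mathsf h_\sigma(a)\ge\log\alpha(a^{-1},B)$. If some conull set meets each $W^-$-orbit within a single $B$-orbit, then $\mathsf h_\sigma(a)\le\log\alpha(a^{-1},B)$, with equality only if $\sigma$ is $B$-invariant.
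\end{thm}

\begin{lem}[{\cite[Prop.~3.3]{MT}}]\label{trans}
Let $\mu$ have hull $E$ and be invariant under an algebraic group $B\subset E$. Let $L\subset E$ be a connected subvariety transverse to $B$ at $1$, and let $D\ni1$ be a proper subvariety of $L$. If $\mu(\Omega)$ is close enough to $1$, there are $g_j\to1$ in $L\setminus D$ with $g_j\Omega\cap\Omega\ne\emptyset$.
\end{lem}

Let $\mu$ be ergodic under a group generated by curves. Let $s$ be a hyperbolic element of the group generated by the rational curves in $\Sigma$, with hyperbolic part $\la$. Let $V^\pm$ be generated by the curves in $\Sigma\cap W^\pm$. Pass to any $k^q$ that is large enough for Lemma~\ref{germ}.

Let $H$ be the Zariski closure of the group generated by the rational curves in $\Sigma$. Let $F$ be the stabilizer, under right translation, of the Zariski closure of $P^-V^+$. Then $\la$ lies in $H$, and Lemma~\ref{germ} gives
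\[
H\subset F,\qquad W_H^\pm=V^\pm,\qquad F\cap W^+=V^+ .
\]

\begin{prop}\label{hyp}
If $\alpha(s,F)\ge1$, then $\alpha(s,V^+)\,\alpha(s,V^-)=1$, and $W_E^-=V^-$ for the hull $E$ of $\mu$.
\end{prop}

\begin{proof}
We may assume $s=\la(\theta)c$.

\emph{Step 1. Setting {\rm(C)} holds for $\V=V^+$ and $M=\GL$.}
The curves in $\W(\la,\delta)$ that preserve $\mu_x$ form a $k^q$-algebraic group. Encode its ideal in a given degree by a point $y(x)$ of a projective space. The map $y$ is equivariant under $\Sigma\cap Z$. By Poincar\'e recurrence $\la$ fixes $y(x)$, so a power of $s$ acts on the values of $y$ by an isometry. Contracting $V^\pm$ by $s^{\mp n}$, we see that $y$ is invariant under $N_H(\la)$. By Lemma~\ref{lift}, $\mu$ is ergodic under $N_H(\la)$ together with the curves in $\Sigma\cap Z$. Lemma~\ref{bd}, applied to the $N_H(\la)$-invariant $\sigma$-algebra, shows that $y$ is constant. So these curves preserve $\mu$.

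\emph{Step 2. The measure $\mu$ is invariant under $F^-=F\cap W^-$.}
Let $\mu'$ be the average of $\mu$ over the compact group generated by $c$. It is invariant under $a=\la(\theta)$, and (C) holds for it too. Take increasing regular sets $\Omega_i$ with $\mu'(\Omega_i)\to1$. For almost every $x$, the forward $a$-orbit of $x$ visits $\Omega_i$ with frequency greater than $1/2$ once $i$ is large. If $x$ and $wx$ are such points, with $w\in W^-$, then Proposition~\ref{drift}(2), applied to $g_j=a^{n_j}wa^{-n_j}$, gives $w\in F^-$.

Almost every $a$-ergodic component $\sigma$ of $\mu'$ is $V^+$-invariant, by the Mautner phenomenon. Theorem~\ref{entropy}, for $a^{-1}$ and for $a$, gives
\[
\log\alpha(a,V^+)\le\mathsf h_\sigma(a)\le\log\alpha(a^{-1},F^-).
\]
The hypothesis $\alpha(s,F)\ge1$ forces equality, so $\mu'$ is $F^-$-invariant. By the Mautner phenomenon so are its $s$-ergodic components, and hence almost all of the translates of $\mu$ that were averaged. Since $c$ normalizes $F^-$, so is $\mu$. Thus $F^-=V^-$, and the first claim follows.

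\emph{Step 3. We have $W_E^-=V^-$.}
Otherwise $V^-$ has a nontrivial $\la$-invariant cross section $\Sc^-$ in $W_E^-$. Lemma~\ref{trans} gives $g_j\to1$ in $\Sc^-(E\cap P^+)\setminus P^+$ joining points of a regular set. For suitable $n_j\to\infty$, the elements $a^{-n_j}g_ja^{n_j}$ subconverge to some $\hat g\in\Sc^-\setminus\{1\}$. But $\hat g\in F^-=V^-$ by Proposition~\ref{drift}(2).
\end{proof}

\subsection{Reduction to a unipotent group}\label{s:red}
Let $\mu$ be $U$-ergodic, with $U$ as in Theorem~\ref{main}. Let $E_q$ be its hull over $k^q$. Call a cocharacter $\la$ \emph{admissible} if, for all large $q$, it lies in the $k^q$-Zariski closure of the group generated by the curves in $\Sigma$, and $W^\pm_{E_q}(\la)\subset\Sigma$. The trivial cocharacter is admissible. Choose an admissible $\la_0$ with as many distinct weights on $k^d$ as possible.

\begin{lem}
The curves in $\Sigma\cap Z(\la_0)$ generate a unipotent group.
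\end{lem}

\begin{proof}
Otherwise some product $s$ of their values is hyperbolic, with hyperbolic part $\la'$ commuting with $\la_0$. Characters are trivial on curves, so Proposition~\ref{hyp} applies to both $s$ and $s^{-1}$. Hence $\la'$ is admissible, and so is $m\la_0+\la'$ for large $m$. As $s$ has determinant $1$ on each weight space of $\la_0$, this cocharacter has more weights than $\la_0$.
\end{proof}

Pass to a large $k^q$, and fix the following notation for the rest of the paper. The hull of $\mu$ is $E$,
\[
N=N_E(\la_0)\subset\Sigma,\qquad M=Z_E(\la_0),
\]
and $V$ is the closed unipotent group generated by the curves in $\Sigma\cap M$. By Lemma~\ref{lift}, $U$ lies in the group generated by $N$ and by curves in $V$ of bounded degree.

We view $\mu$ on its $E$-orbit $X=E/\Gamma_E$. Let $\bar\mu$ be its image on $Y=E/\overline{N\Gamma_E}$. By Lemma~\ref{normal}, the $N$-invariant probability measures on $X$ correspond bijectively and $E$-equivariantly to the probability measures on $Y$. Thus $\Sigma\cap M$ is the stabilizer of $\bar\mu$ in $M$, and curves in $V$ of bounded degree act ergodically on $\bar\mu$.

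If $g\in E$ is near $1$, it acts on $Y$ through its $M$-component in $W_E^-(\la_0)MW_E^+(\la_0)$. Lemma~\ref{hull} therefore gives the following.
\begin{equation}\label{avoid}
\parbox{.85\textwidth}{If $\bar\mu(\Omega)>0$, there are $g_j\to1$ in $M$ with $g_j\Omega\cap\Omega\neq\emptyset$ that avoid any given countable family of proper subvarieties of $M$.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{perfect}]
The image of $U$ in $E/N$ is nilpotent, so $U\subset N$. Now apply Lemma~\ref{normal}.
\end{proof}

\section{A torus in the normalizer}\label{s:torus}

Let $H$ be the Zariski closure of the normal closure of $V$ in $M$. If $V\subset W^+(\la)$, let $\V(\la,\delta)$ be the group of curves in $\W(\la,\delta)$ with values in $V$. For small $\delta$ it satisfies (L) on $(Y,\bar\mu)$.

\begin{prop}\label{torus}
Suppose that no grading satisfies both $V\subset W^+$ and $M\subset P^+$. Then there are a nontrivial cocharacter $\la_1$ of $H$ and some $q$ such that, after passing to $k^q$, the Zariski closure $\bar V$ of $V$ has the following properties.
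\begin{enumerate}
\item $\la_1$ normalizes $\bar V$, and $W^+_{\bar V}(\la_1)\subset V$.
\item $f(\la_1(a))$ is a polynomial in $a$ for every right $\bar V$-invariant regular function $f$ on $\GL$.
\end{enumerate}
\end{prop}

The proof occupies this section.

\subsection{An extremal grading}
By a countable closure construction, choose a countable subfield $k_0\ni\theta$ with these properties:
\begin{itemize}
\item $k_0=\bigoplus_{i<p}\theta^ik_0^p$;
\item $V$ is triangular in some $k_0$-basis;
\item for each $k_0$-rational finite dimensional subspace $R\subset\Mat_d(k[t])$, the curves in $V$ lying in $1+R$ have a dense subset defined over $k_0$.
\end{itemize}
Fix finitely many curves $u_i$ in $V$, defined over $k_0$, whose nonconstant coefficients span the same space as those of all curves in $V$. A \emph{$k_0$-grading} is a grading on a $k_0$-basis.

Let $\Omega$ be regular for all the groups $\V(\la,\delta)$ satisfying (L), where $\la$ is a $k_0$-grading with rational weights and $\delta$ is rational. By \eqref{avoid}, choose $g_j\to1$ with $g_j\Omega\cap\Omega\neq\emptyset$ such that $g_j\notin P^+(\la)$ for every $k_0$-grading with $V\subset W^+(\la)$. From now on limits are taken along a fixed nonprincipal ultrafilter.

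For a linear form $\ell$ on $\Mat_d(k_0)$, consider the sequence $-\log|\ell(g_j-1)|$. These sequences have only finitely many orders of growth, because the forms of at least a given order make up a subspace. So among the $k_0$-gradings with $V\subset W^+$ there is one for which
\[
n_j=-\log\max_{\la_{il}<0}|(g_j)_{il}|
\]
has the largest order of growth. Fix this sequence $n_j$. For the same reason, $\nu(\ell)=\lim-n_j^{-1}\log|\ell(g_j-1)|\in[0,\infty]$ takes finitely many values. Write $\nu_{il}$ for its value on a matrix entry.

Call a pair $(\la,\tau)$, with $\la$ a $k_0$-grading, \emph{feasible} if
\begin{equation}\label{lp}
\nu_{il}\ge-\la_{il}\ \text{ for all }i\neq l,\qquad
\la_{il}\ge m\tau\ \text{ whenever $E_{il}t^m$, $m\geq1$, occurs in some }u_{i'} .
\end{equation}
As the basis varies, \eqref{lp} runs through finitely many linear programs. The grading that defines $n_j$ gives a feasible pair with $\tau>0$. If $\tau$ were unbounded, a recession direction would be a grading with $V\subset W^+$ and $\nu_{il}=\infty$ whenever $\la_{il}<0$. This contradicts the choice of $n_j$. We may therefore fix a feasible pair $(\la,\tau)$ with $\tau>0$ maximal. In particular $V\subset W^+(\la)$.

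Let $\delta$ be small, rational, and different from all the ratios $\la_{il}/m$. Then there are $n_j'=(1-o(1))n_j$ such that, for $\V=\V(\la,\delta)$,
\begin{equation}\label{absorb}
\|g_j-1\|_{n_j'}\to0,\qquad\|\psi_j-1\|_0\to0\ \text{ uniformly on }\V_{n_j'} .
\end{equation}
To see this, fix $\ve>0$. A rational grading close to $\la$ with the same flag has the same $\W$ and the same drift. Its box at time $(1-\ve)n_j$ contains the $\la$-box at time $(1-2\ve)n_j$. Apply Proposition~\ref{drift}(1) to it, and let $\ve\to0$ slowly.

\subsection{The Levi part of the drift}
Call a sequence in $k$ \emph{moderate} if it is at most $e^{o(n_j)}$, and \emph{negligible} if it is at most $e^{-cn_j}$ for some $c>0$. The moderate sequences modulo the negligible ones form a field $\K\supset k$. It satisfies $\K=\K^q\otimes_{k^q}k$, so it is separable over $k_0$.

Choose $\mathbb Q$-linear maps $x\mapsto x_j$ from the $\mathbb Q$-span of the weights to $\mathbb Q$, such that $x_j/n_j\to x$ and each $x_j$ is eventually an integer. Let $\theta^x$ denote the sequence $\theta^{x_j}$. For a sequence of matrices $X_j$, or of curves of bounded degree, let $\hat X$ be the matrix over $\K$ with entries $\theta^{-\la_{il}}(X_j)_{il}$, provided these are moderate. By \eqref{lp}, $\hat g$ exists and lies in $P^-(\K)$.

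The \emph{slope} of $E_{il}t^m$ is $\la_{il}/m$. Let $\V^{\ge r}$ be the group of curves in $V$ involving only slopes $\ge r$. Let $\ini_r$ be the homomorphism on it that discards the terms of slope $>r$. Let $V_0$ be the algebraic group generated by the values of all the curves $\ini_r(\xi)$, for $r>0$ and $\xi\in\V^{\ge r}$. It is connected and defined over $k_0$. It is normalized by the diagonal torus $T$ whose cocharacters span the smallest rational subspace containing $\la$.

A \emph{word} is a sequence of curves of the form $\eta_j(t)=\prod_i\xi_i(\theta^{r_i}t)$, with $\xi_i\in\V^{\ge r_i}$ fixed. It satisfies $\hat\eta=\prod_i\ini_{r_i}(\xi_i)$, and the values of such $\hat\eta$ are Zariski dense in $V_0$.

\begin{lem}\label{hn}
If $\sigma_j\in\V(\la,\delta)$ and $\hat\sigma$ exists, then $\hat\sigma$ is a curve in $V_0$.
\end{lem}

\begin{proof}
Let $r$ be the least slope that occurs. The image of $\ini_r$ is closed by Theorem~\ref{alg}, so $\ini_r$ is open onto its image. Thus bounded sequences have bounded lifts, and by dilation moderate sequences have moderate lifts. Hence $\ini_r(\sigma_j)=\ini_r(D_{\theta^r}\xi_j)$ with $\xi_j\in\V^{\ge r}$ moderate. The reduction of $D_{\theta^r}\xi_j$ is a curve in $V_0$. Divide by it and continue with the next slope.
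\end{proof}

\begin{lem}\label{nonconst}
The function $v\mapsto\Delta(v\hat g)$ is not constant on $V_0$.
\end{lem}

\begin{proof}
We first show that $V_0\hat g$ lies in the Zariski closure of $P^-V_0$. Let $\eta_j$ be a word. For small $\delta$ there are $\rho_j$, with $|\rho_j|=e^{-\delta n_j+o(n_j)}$, such that $D_{\rho_j}\eta_j\in\V_{n_j'}$. Apply \eqref{fact} to this curve, undo the dilation, and reduce to $\K$. By \eqref{small} and \eqref{absorb} all three factors reduce, and $b$ reduces to $1$. So
\[
\hat g^{-1}\hat\eta\,\hat g=\hat p\,\hat\sigma',
\]
where $\hat\sigma'$ is a curve in $V_0$ by Lemma~\ref{hn}. A monomial of $\hat p$ with $\la_{il}>0$ has degree at least $\la_{il}/\delta$. Letting $\delta\to0$, we find that the $W^+$-component of $\hat g^{-1}\hat\eta\hat g$ lies in $V_0(\K[[t]])$. This proves the claim.

Now suppose $\Delta(v\hat g)$ is constant. Then $\hat g$ belongs to
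\[
F'=\{f\in\GL_d(\bar\K):V_0f\subset P^-V_0\}.
\]
This set is closed under products. It is Zariski closed, being defined by the conditions that $f$ preserve the closure of $P^-V_0$ and that $\Delta(vf)$ be independent of $v$. So it is a group. It contains $V_0$ and $T$, and it is stable under ${\rm Aut}(\bar\K/k_0)$.

Let $R$ be the unipotent radical of $F'^\circ$. The quotient of $F'^\circ$ by the parabolic subgroup $(F'^\circ\cap P^-)R$ is complete and homogeneous under the unipotent group $V_0$, so it is a point. It follows that $V_0\subset R$. Hence $V_0-1$ generates a nilpotent ideal in the algebra spanned by $F'$.

Let $\mathfrak G$ be the smallest $k_0$-subspace with $\hat g\in\mathfrak G\otimes\K$. By separability the conjugates of $\hat g$ span $\mathfrak G\otimes\bar\K$. Let $\mathfrak A$ be the $k_0$-algebra generated by $\mathfrak G$, the projections onto the weight spaces, and the nonconstant coefficients of the curves $\ini_\tau(u_i)$. These coefficients generate a nilpotent ideal $\mathfrak I\subset\mathfrak A$.

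Choose a $\la$-homogeneous basis adapted to the filtration $\mathfrak I^mk_0^d$, and let $\la'$ have weight $m$ on its $m$-th step. Then $\mathfrak A$ has $\la'$-weights $\ge0$, and $\mathfrak I$ has $\la'$-weights $\ge1$. In this basis, equality in the first condition of \eqref{lp} means $\hat g_{il}\ne0$, so it implies $\la'_{il}\ge0$. Equality in the second implies $\la_{il}'\ge1$. So for small $\ve>0$ the grading $\la+\ve\la'$ is feasible with a larger $\tau$. This is a contradiction.
\end{proof}

Fix a word $\eta_j$ for which $\Delta(\hat\eta(t)\hat g)$ is not constant. Let $z_j(t)$ be the $Z$-component of $g_j^{-1}\eta_j(t)g_j$ in $W^-ZW^+$. It is a rational curve of bounded degree. Its reduction $z(t)$ over $\K$ is the $Z$-component of $\hat g^{-1}\hat\eta(t)\hat g$, and $\Delta(z(t))$ is a nonconstant polynomial.

\subsection{The normalizers}
Put $\V[J]=\V(\la,1/J)$, and let $L_J$ be the closure of the group of its values. The group $\V[J]$ is algebraic over some $k^{q(J)}$, and we let $q(J)$ increase to infinity. Let $Q_J$ be the identity component, over $k^{q(J)}$, of the normalizer of $\V[J]$ in $H\cap P^+$. The groups $Q_J$ decrease, and $Q_J$ normalizes $L_{J'}$ for $J'\le J$.

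We use Greenberg's theorem \cite{Gr}: for a fixed system of polynomial equations over a local field, an integral point that solves it up to a small error $\ve$ lies within $C\ve^c$ of an exact solution.

\begin{lem}\label{near}
For each $J$ there is $c>0$ such that the following holds for all small $\delta$ as in \eqref{absorb} and all large $j$. If $|t|\le e^{-2\delta n_j}$, then the coset $g_j^{-1}\eta_j(t)g_jV$ contains an element within $e^{-cn_j}$ of $Q_J$ and of norm at most $1$.
\end{lem}

\begin{proof}
Let $\B_j$ be the group of values of $\V_{n'_j}$. By \eqref{absorb} there are congruence subgroups $O_j\ni g_j$, shrinking to $1$, with $\B_jg_j\subset O_j\B_j$. So $g_j$ and $\B_j$ permute $O_j\backslash O_j\B_j$, and the group they generate lies in $O_jV$.

Take any sequence of admissible values of $t$, and let $h_j$ be the value at $1$ of $\psi_j(D_t\eta_j)$. It lies in this group, in $H$, and in the required coset, and $h_j\to1$. Since $\|h_j\|_{n_j'}\le1$, we can write $h_j=w_jp_j$ with $p_j\in P^+$, $w_j\in W^-$ and $\|w_j-1\|_0\le e^{-c_0n_j}$. Here $c_0$ depends only on $\la$.

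Fix $\xi\in\V[J]$. Take $R_j\in k^{q(J)}$ of size about $e^{c_1n_j}$, where $c_1$ is small in terms of $J$ and $\la$ only. For $|x|\le1$ we have $\xi(R_jx)\in\B_j$, so $h_j^{-1}\xi(R_jx)h_j\in O_jV$. Since $c_1$ is small, $p_j^{-1}\xi(R_jx)p_j\in O_j'V$ for some neighborhoods $O_j'$ shrinking to $1$.

Let $b_j$ be the component of $D_{R_j}(p_j^{-1}\xi p_j)$ in the cross section for $\V[J]$. Then $b_j(x)\in O_j'V$ for $|x|\le1$. If $b_j$ were unbounded, we could find $a_j\to0$ with $D_{a_j}b_j\to b\ne1$ in the cross section. All values of $b$ would lie in $V$, which is impossible.

So $b_j$ is bounded. By equivariance, the cross section component of $p_j^{-1}\xi p_j$ is within $O(|R_j|^{-1})$ of $1$. Apply this to finitely many $\xi$ generating a Zariski dense subgroup of $\V[J]$. It shows that $p_j$ satisfies the equations of the normalizer of $\V[J]$ in $H\cap P^+$ with an exponentially small error, at a rate independent of $\delta$. Greenberg's theorem finishes the proof.
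\end{proof}

The $Z$-component of the element in Lemma~\ref{near} is $z_j(t)$. A polynomial of degree $D$ that is $O(e^{-cn_j})$ on $|t|\le e^{-2\delta n_j}$ has coefficients $O(e^{(2\delta D-c)n_j})$. These are negligible when $\delta$ is small. Clearing the denominators of $z_j$, we obtain two consequences.
\begin{itemize}
\item[(i)] For all $J$ and $q$, every $k^q$-polynomial that vanishes on the image of $Q_J$ in $Z$ vanishes at $z(t)$, for $t\in\K$.
\end{itemize}
Every character $\chi$ of $Q_J$ has a power that factors through its image in $Z$. So (i) allows us to define the rational number $\deg\chi(z(t))$, where $t$ ranges over $\K^{q(J)}$.
\begin{itemize}
\item[(ii)] Let $\chi$ be the determinant of a $Q_J$-subquotient of a $Q_J$-stable space of $V$-fixed vectors, in a representation of $\GL$ over $k^{q(J)}$. Then $\deg\chi(z(t))\ge0$.
\end{itemize}
Indeed, the element in Lemma~\ref{near} acts on $V$-fixed vectors as $g_j^{-1}\eta_j(t)g_j$ does. So a power of $\chi(z_j(t))$ is within $O(e^{-cn_j})$ of a polynomial of bounded degree on the small disc. Therefore the same power of $\chi(z(t))$ is a polynomial.

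\subsection{Proof of Proposition~\ref{torus}}
For large $J$, the $k$-algebras generated by $Q_J$ on $k^d$ and on $\Mat_d(k)$ (by conjugation) do not depend on $J$. Consider only such $J$, and fix composition series of these two modules that refine the filtrations given by $\la$. On each factor $I$ the group $Q_J$ acts through $Z$. By (i), $z(t)$ acts on $I\otimes\K$. Put
\[
\wt(I)=\deg\det(z(t)|I)/\dim I .
\]
Since $\Delta(z(t))$ has positive degree, $\wt(I)\neq0$ for some factor $I$ of $k^d$.

\emph{Step 1. There is $q_0$ such that, if $\wt(I)\ne0$ and $q\ge q_0$, every $Q_J$-stable $k^q$-subspace of $I$ is a $k^{q_0}$-subspace.}
Let $\mathfrak B$ be the $k^q$-algebra generated by $Q_J$ on $I$. Its $k$-span is simple, so $\mathfrak B$ has no nilpotent ideals and no nontrivial central idempotents. Thus $\mathfrak B$ is simple.

Let $z_mt^m$, with $m\ge1$, be a nonzero Taylor term of $z(t)|I$. Take $q_0$ at least the $p$-part of $m$, for each of the finitely many $I$. By (i), $c^mz_m\in\mathfrak B\otimes\K^q$ for all $c\in k$. The additive span of the $m$-th powers contains $k^{q_0}$, so $k^{q_0}z_m\subset\mathfrak B\otimes\K^q$. Hence the ideal $\{A\in\mathfrak B:k^{q_0}A\subset\mathfrak B\}$ is nonzero, and so it contains $1$.

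\emph{Step 2. The cocharacters $\la^J$.}
Take a maximal torus of $Q_J$ over $k^{q(J)}$. Let $S$ be its largest split subtorus that is central in the geometric reductive quotient. The rational characters of $Q_J$ form a subgroup of finite index in the character group of $S$. So there is a rational cocharacter $\la^J$ of $S$ with
\[
\langle\chi,\la^J\rangle=\deg\chi(z(t))\qquad\text{for all such }\chi .
\]
It acts by a scalar on each irreducible $Q_J$-module over $k^{q(J)}$. Since $\mathfrak B$ is simple, it acts on each $I$ with the single weight $\wt(I)$. After multiplying all the $\la^J$ by one positive integer, they become nontrivial cocharacters of $H$ whose weights do not depend on $J$.

\emph{Step 3. The expanded subgroups stabilize.}
Let $J'\le J$, and put $L_{J'}^+=L_{J'}\cap W^+(\la^J)$. This group is invariant under $\la^J(k^{q(J')\times})\subset Q_{J'}$. By Theorem~\ref{alg} it is algebraic over a field $k^q$ that depends on $J'$ but not on $J$.

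For such $q\ge q_0$, let $\mathfrak v\subset\Mat_d(k)$ be the Lie algebra of the $k^q$-Zariski closure of $L_{J'}$. Lemma~\ref{germ}(2) gives
\[
q^{-1}\dim_{k^q}L_{J'}^+=q^{-1}\sum_{\wt(I)>0}\dim_{k^q}{\rm gr}_I\mathfrak v .
\]
The left side does not depend on $q$, and the right side does not depend on $J$. By Step 1 the common value lies in $q_0^{-1}\mathbb Z$. It is at most $d^2$ and is nondecreasing in $J'$, so it is constant from some $J_0$ on. Therefore
\[
L_J\cap W^+(\la^J)=L_{J_0}\cap W^+(\la^J)\qquad(J\ge J_0),
\]
and this group is algebraic over a field $k^q$ independent of $J$.

\emph{Step 4. Conclusion.}
Fix this $q$. Choose $J$ so large that $q(J)\geq q$ and $L_J$ is $k^q$-Zariski dense in $V$, and put $\la_1=\la^J$. Then $Q_J$ normalizes $\bar V$, and Lemma~\ref{germ}(2) gives $W^+_{\bar V}(\la_1)=L_J\cap W^+(\la_1)\subset V$. This is (1). By (ii) and Step 2, $\la_1$ has nonnegative weights on the right $\bar V$-invariant regular functions. This is (2). \qed

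\section{Proof of Theorem~\ref{main}}\label{s:proof}

We keep the notation of \S\ref{s:red}.

\subsection{No escape of mass}

\begin{lem}\label{tight}
Assume {\rm(A)} or {\rm(B)}. Let $\la$ be a cocharacter of the smallest normal algebraic subgroup $E'\subset E$ containing the curves in $\Sigma$. Let $s=\la(\theta)$, and let $K\subset E$ be a compact open subgroup. For every $\ve>0$ there is $C$ such that, for all $n$,
\[
\mu\{x:|{\rm Stab}(x)\cap s^nKs^{-n}|>C\}<\ve .
\]
\end{lem}

\begin{proof}
Under (B) this is immediate, since $E\subset G$. Under (A), the points of $X$ define lattices $g\,\F[\theta]^d$. Their covolume is almost everywhere constant, and $\det s=1$. By Mahler's criterion it suffices to bound, uniformly in $n$, the measure of those $x$ for which $s^{-n}x$ has a short vector.

We use quantitative nondivergence \cite{Gh,KT}, in the following form. Let $h:k^m\to\GL$ be polynomial, let $B\subset k^m$ be a ball, and let $\rho$ be small. Suppose $\sup_B\|h(t)y\|\ge\rho$ for every nonzero decomposable $y\in\bigwedge^i\F[\theta]^d$ and every $i$. Then the proportion of $t\in B$ for which $h(t)\F[\theta]^d$ has a nonzero vector shorter than $\ve\le\rho$ is at most $C(\ve/\rho)^\beta$. The constants $C,\beta>0$ depend only on $k$, $m$, $d$ and $\deg h$.

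Let $\omega(t_1,\dots,t_m)$ be a product of curves in $\Sigma$ that generate a Zariski dense subgroup of the group generated by all of them. There are countably many $y$. So by Lemma~\ref{hull}, for almost every $x=g\Gamma$, each vector $gy$ fixed by $\omega$ is fixed by all $E$-conjugates of $\omega$. It is then fixed by $E'$, and hence by $s$.

Let $\rho(x)>0$ be small and at most every $\|gy\|$. Fix $n$ and put $h(t)=s^{-n}\omega(t)g$. If $\omega$ fixes $gy$, then $\|h(t)y\|=\|gy\|\ge\rho(x)$. Among the other $y$, only finitely many have $\|h(0)y\|<\rho(x)$, and for these $h(t)y$ is unbounded. So the estimate applies on all large balls about $0$. As $\omega(t)$ preserves $\mu$, the measure in question is at most $\int\min\{1,C(\ve/\rho(x))^\beta\}\,d\mu$. This is independent of $n$ and tends to $0$ with $\ve$.
\end{proof}

\subsection{The conclusion of the proof}

\begin{prop}\label{unip}
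Assume {\rm(A)} or {\rm(B)}. There is a grading with $V\subset W^+$ and $M\subset P^+$.
\end{prop}

\begin{proof}
Suppose not. Take $\la_1$ from Proposition~\ref{torus} and pass to the field $k^q$ given there, keeping the groups $E$ and $M$. Below, $W^\pm$, $P^\pm$ and $\Delta$ refer to $\la_1$. Put $s_1=\la_1(\theta)$ and $V^+=W^+_{\bar V}\subset V$.

By Lemma~\ref{comp}, setting (C) holds on $(Y,\bar\mu)$ with $\V=V^+$. Choose a regular set $\Omega$ of positive measure such that, for $x\in\Omega$, the measure $\bar\mu_x$ is $V^+$-ergodic and all curves in $M$ preserving it lie in $V$. Call $\hat g$ a \emph{limit} if it arises from $\Omega$ as in Proposition~\ref{drift}(2).

\emph{Step 1. A volume inequality.}
As in Lemma~\ref{nonconst}, the condition $V^+f\subset P^-V^+$ on geometric points defines an algebraic group $F'$, and $\Delta$ is a character of $F'$. This group contains $\la_1$ and $\bar V=W^-_{\bar V}Z_{\bar V}V^+$. Put $A=F'\cap W^-_M$, and let $H'$ be the algebraic group generated by $\bar V$ and $A$. Then $W_{H'}^+=V^+$ and $W_{H'}^-=A$.

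The rational curve $\la_1(1+t)$ normalizes $H'$, and it is $H'$-quasiregular by Proposition~\ref{torus}(2). The character $\Delta$ is trivial on $H'$ but not on $\la_1$. By Lemma~\ref{obs}, $\det_{H'}(\la_1(a))$ is a positive power of $a$. That is,
\begin{equation}\label{deficit}
\alpha(s_1,V^+)>\alpha(s_1^{-1},A).
\end{equation}

\emph{Step 2. Some limit does not lie in $A$.}
Suppose all limits lie in $A$. Put $\la=m\la_0+\la_1$ with $m$ large, and $s=\la(\theta)$. Consider the groups
\[
B^+=W_E^+(\la_0)V^+\subset\Sigma,\qquad B^-=W_E^-(\la_0)A .
\]
The characters of $E$ are trivial on $\la$, and $\alpha(s,M)=1$. So \eqref{deficit} gives
\[
\alpha_+:=\alpha(s,B^+)>\alpha_-:=\alpha(s^{-1},B^-).
\]

Let $\Omega_1\subset X$ be a compact set of positive measure lying over $\Omega$. Let $K\subset E$ be a principal congruence subgroup in a basis adapted to $\la$. For a smaller such subgroup $K'$, put $K_n=K'\cap s^nKs^{-n}$. We claim that, if $K'$ is small and $n$ is large,
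\[
g\in K_n\ \text{ and }\ g\Omega_1\cap\Omega_1\ne\emptyset\quad\Longrightarrow\quad s^{-n}gs^n\in(K\cap sKs^{-1})(K\cap B^-).
\]
Otherwise there are such $g_j\to1$ and $n_j\to\infty$ for which $s^{-n_j}g_js^{n_j}$ converges to an element of $W_E^-(\la)\setminus B^-$. The $M$-components of the $g_j$ then give a limit outside $A$. This proves the claim.

Thus each $K_n$-orbit contains at most $\alpha_-$ orbits of $K_{n+1}$ that meet $\Omega_1$. So $\Omega_1$ is covered by $O(\alpha_-^n)$ orbits of $K_n$.

On the other hand, let $v$ run over representatives of $(B^+\cap s^nKs^{-n})/(B^+\cap K')$. The sets $vK_nx$ have equal measure, and they cover no point more than $|{\rm Stab}(x)\cap s^nKs^{-n}|$ times. Hence
\[
\mu(K_nx)\le O(\alpha_+^{-n})\,|{\rm Stab}(x)\cap s^nKs^{-n}| .
\]
By Lemma~\ref{tight}, applied before the passage to $k^q$, we get $\mu(\Omega_1)/2\le O((\alpha_-/\alpha_+)^n)$. This is absurd for large $n$.

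\emph{Step 3. A hyperbolic element.}
Let $\hat g\notin A$ be a limit, with base point $x\in\Omega$. By Proposition~\ref{drift}(2), $\Delta(v\hat g)$ is not constant on $V^+$. Choose a curve $\eta$ in $V^+$ for which $\Pi(t)=\Delta(\eta(t)\hat g)$ is not constant, and let $\phi$ be given by Proposition~\ref{drift}(3). Let $\nu$ be the $N$-invariant lift of $\bar\mu_x$ to $X$. It is ergodic under $NV^+$ and invariant under $\phi$.

Choose $t_0\in k$ of larger absolute value than all the roots $r_i$ of $\Pi$, and put $s=\phi(t_0)$. Since $|\Delta(s)|>1$, the element $s$ is hyperbolic. Let $\la'$ be its hyperbolic part. Pass to a large $k^q$, and put $\phi_0(t)=\phi(t_0t)$ for $t\in k^q$. If a character $\chi$ of the group generated by $\phi_0$ is a polynomial along $\phi_0$, then this polynomial has the form $\prod_i(1-t_0t/r_i)^{m_i}$ with $m_i\ge0$. Consequently
\begin{equation}\label{char}
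|\chi(s)|\ge1,\quad\text{with equality only if $\chi\circ\phi_0$ is constant.}
\end{equation}

Let $F$ be the group attached to $\nu$ and $s$ in \S\ref{s:hyp}. It contains $V^+$ and $\phi_0$, so $\det_F\circ\phi_0$ is a polynomial. By \eqref{char}, $\alpha(s,F)\ge1$. Proposition~\ref{hyp} now gives
\begin{equation}\label{balance}
\alpha(s,V_\nu^+)\,\alpha(s,V^-_\nu)=1,
\end{equation}
where $V_\nu^\pm\subset W_E^\pm(\la')$ is generated by the curves in $W^\pm(\la')$ that preserve $\nu$.

\emph{Step 4. The contradiction.}
Let $V_x$ be the Zariski closure of the group generated by the curves in $M$ that preserve $\nu$. By the choice of $\Omega$ it is unipotent. It contains $V^+$ and is normalized by $\phi_0$.

Decompose $W_E^\pm(\la')$ according to the sign of the $\la_0$-weights. The negative and positive parts lie in $N$, and so in $V_\nu^\pm$. The $M$-component of a curve in $V_\nu^\pm$ is again a curve preserving $\nu$. So, by Lemma~\ref{germ}, $V_\nu^\pm\cap M=W^\pm_{V_x}(\la')$. The left side of \eqref{balance} therefore equals
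\[
\alpha(s,W_E^+(\la_0))\,\alpha(s,W_E^-(\la_0))\,\alpha(s,V_x).
\]
The first two factors come from characters of $M$, and they equal $1$ by the last assertion of Proposition~\ref{drift}(3). Thus $\alpha(s,V_x)=1$, and by \eqref{char} the polynomial $\det_{V_x}\circ\phi_0$ is constant.

The character $\Delta^q$ of $P^+$ is defined over $k^q$ and is trivial on unipotent elements. Lemma~\ref{obs} shows that it is constant along $\phi_0$. But $\Delta(\phi_0(t))=\Pi(t_0t)$ is not constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\la$ be given by Proposition~\ref{unip}, and put $\V=\V(\la,\delta)$. Take $\delta$ so small that $U$ lies in the closed group $B$ generated by $N$ and the values of $\V$. Let $\Omega\subset Y$ be a regular set of positive measure.

We claim that every $g\in M$ close enough to $1$ with $g\Omega\cap\Omega\ne\emptyset$ normalizes $\V$. Suppose $g_j\to1$ are counterexamples. Since $g_j\in P^+$, it normalizes $\W(\la,\delta)$, and $\|g_j-1\|_n\le\|g_j-1\|_0$ for all $n\geq0$. Thus $p_j=1$ in \eqref{fact}, and $b_j(\sigma)\neq1$ for some $\sigma\in\V$. Dilating $\sigma$ shows that $b_j$ is unbounded on $\V$. For $n_j$ growing fast enough, this contradicts Proposition~\ref{drift}(1).

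Let $Q$ be the normalizer of $B$ in $E$. It contains $N$ and the elements $g$ just described. So, near each of its points, the preimage of $\Omega$ in $X$ lies in a single $Q$-orbit. Hence some $Q$-orbit has positive measure, and by ergodicity it has full measure. The group $B$ is normal in $Q$, is unimodular, and acts ergodically on $\mu$. By Lemma~\ref{normal}, $\mu$ is the invariant measure on an orbit of a closed subgroup of $Q$. This orbit has finite volume, so it is closed, and $\mu$ is homogeneous.
\end{proof}

\end{document}
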